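# Near-optimal sum-of-squares lower bounds for coloring random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that degree-$2d$ sum-of-squares (SoS) cannot refute $k$-colorability of $G(n,1/2)$ once $k\ge\sqrt n\,(\log n/d)^{O(d)}$, even when every vertex must receive exactly one color. For every constant degree, this locates the threshold within a polylogarithmic factor. For $k=n^{1/2+\varepsilon}$, it raises the degree bound of Kothari and Manohar from $\Omega(\varepsilon^2\log n)$ to $\Omega(\varepsilon\log n/\log(1/\varepsilon))$, while degree $O(\varepsilon\log n)$ suffices to refute. We obtain the same improvement for the planted clique lower bound of Barak et al.

## 1. Results

Logarithms are base 2, and $T=\lceil\log n\rceil$.

A *degree-$D$ pseudo-expectation* for a system of polynomial equations is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$. It satisfies $\tilde{\mathbb E}[1]=1$, $\tilde{\mathbb E}[f^2]\ge0$, and $\tilde{\mathbb E}[fh]=0$ for each equation $h=0$, whenever the degrees permit. Its existence rules out a degree-$D$ SoS refutation. For a graph $G$ on $[n]$ we use two systems:

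- $\mathrm{IS}(G)$: $x_i^2=x_i$, and $x_ix_j=0$ for $ij\in E(G)$.
- $\mathrm{Col}_k(G)$: $y_{ic}^2=y_{ic}$; $y_{ic}y_{jc}=0$ for $ij\in E(G)$; $y_{ic}y_{ic'}=0$ for $c\ne c'$; and $\sum_{c\in[k]}y_{ic}=1$.

### Previous results for $G(n,1/2)$

Kothari and Manohar [KM] proved a degree lower bound of $\Omega(\varepsilon^2\log n)$ at $k=n^{1/2+\varepsilon}$, for a weaker system in which a vertex may have several colors. At degree $d$ this means $k=\sqrt n\,2^{O(\sqrt{d\log n})}$. Potechin and Xu [PX] treated the exact formulation and obtained degree $\Omega(\log n)$ for each fixed $\varepsilon>0$. (I could not consult the full text of [PX], and quote it only in this qualitative form.)

Any coloring lower bound gives a pseudo-expectation for $\mathrm{IS}(G)$ of value $\tilde{\mathbb E}\sum_i x_i\ge n/k$. After complementing $G$, this is a planted clique lower bound. Above degree 4, the best value I know of is $\sqrt n\,2^{-O(\sqrt{d\log n})}$, due to Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [BHK+]. So the loss $2^{O(\sqrt{d\log n})}$ for coloring cannot be reduced without also improving [BHK+].

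At degree 4, the clique value is known within polylogarithmic factors [HKP, RS], and recently within a constant factor [XFQT]. A polylogarithmic loss at all constant degrees was claimed in arXiv:1307.7615, but that proof was flawed and was superseded by the weaker bound of [MPW].

### New results

Below, $c$ and $C$ denote positive absolute constants, and $n$ is sufficiently large.

**Theorem 1 (coloring).** With probability at least $1-2^{-T^3}$ over $G\sim G(n,1/2)$, the system $\mathrm{Col}_k(G)$ has a degree-$2d$ pseudo-expectation for all integers $1\le d\le T/8$ and
$$k\ge\sqrt n\,(T/d)^{Cd}.$$

**Theorem 2 (independent set and clique).** With the same probability, for every integer $1\le d\le T/4$, the system $\mathrm{IS}(G)$ has a degree-$2d$ pseudo-expectation with
$$\tilde{\mathbb E}[x_i]\ge n^{-1/2}(T/d)^{-Cd}\quad\text{for all }i.$$

**Theorem 3 (reduction).** Let $G$ be any graph on $[n]$. Suppose $\mathrm{IS}(G)$ has a degree-$4d$ pseudo-expectation with $\tilde{\mathbb E}[x_i]\ge\rho>0$ for all $i$. Then $\mathrm{Col}_k(G)$ has a degree-$2d$ pseudo-expectation for every $k\ge C(\rho^{-1}d\log n+8^d)$.

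Unlike the reduction in [KM], Theorem 3 gives the exact constraints and needs no eigenvalue hypothesis. Theorem 1 follows from Theorem 2, applied with $2d$, and Theorem 3, because $d\log n$ and $8^d$ are at most $(T/d)^{O(d)}$.

**Corollary 4.** Let $C\log\log n/\log n\le\varepsilon\le1/4$ and $k=\lceil n^{1/2+\varepsilon}\rceil$. With high probability, the least degree $D$ at which $\mathrm{Col}_k(G)$ has no pseudo-expectation satisfies
$$c\,\frac{\varepsilon\log n}{\log(1/\varepsilon)}\le D\le C\varepsilon\log n .$$
The lower bound also holds for $1/4<\varepsilon\le1/2$.

Whether the factor $\log(1/\varepsilon)$ can be removed remains open.

### Method and credit

Pseudo-calibration [BHK+] writes $\tilde{\mathbb E}[\prod_{i\in S}x_i]$ as a sum over graphs on $S$ and some extra vertices. There are $2^{\Theta(t^2)}$ graphs on $t$ extra vertices, and this causes the $\varepsilon^2$.

We give every edge at an extra vertex a small weight, which removes that growth. Edges inside $S$ must keep weight 1 to enforce the constraints, and this mismatch breaks the usual positivity proof. We repair it by ordering the extra vertices at random and letting each one set the weight of its edges to later vertices. A very late extra vertex can then imitate a vertex of $S$ (Lemma 10). This is the main new idea.

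Ribbons, the recursive factorization and the intersection tradeoff come from [BHK+]; see also [PR]. Lemma 5 is a graph-matrix bound in the style of [AMP]. Tensoring the independent-set solution is the idea of [KM]. We prove the versions we need.

## 2. Proof of Theorem 3

If $k\ge n$, use a true coloring. So assume $k<n$, and hence $8^d<n$.

A *local system* $\mu$ assigns to each $S\subseteq[n]$ with $|S|\le2d$ a probability distribution on proper $k$-colorings of $G[S]$, consistently under restriction. It defines a normalized functional on polynomials of degree at most $2d$ that satisfies all equations of $\mathrm{Col}_k(G)$. Only positivity has to be arranged.

Write a polynomial of degree at most $d$ as $f=\sum_{|S|\le d}f_S$, where $f_S$ is a function on proper colorings of $S$. Put $\|f\|=\sum_S\|f_S\|_\infty$ for the chosen representation.

**Nearly positive systems.** For $I\subseteq S$ and $|S|\le2d$, the numbers $\tilde{\mathbb E}[\prod_{i\in I}x_i\prod_{i\in S\setminus I}(1-x_i)]$ are pseudo-expectations of squares. They form consistent distributions on independent subsets $I$ of $S$.

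For each set $B$ of $2d$ colors, split the other colors into $m=k-4d$ main colors and $2d$ spare colors. Given $R\subseteq[n]$ with $|R|\le d$ and a proper coloring $\alpha:R\to B$, define $\mu^{B,R,\alpha}$ on $S$ as follows.

1. For each main color, independently sample an independent subset of $S$.
2. Give each covered vertex the first main color whose set contains it.
3. Give the uncovered vertices distinct, uniformly random spare colors.
4. Overwrite the colors on $R\cap S$ by $\alpha$.

This defines $n^{O(d)}$ local systems. We claim that each satisfies
$$\mu[f^2]\ge\mu[f]^2-8d(1-\rho)^m\|f\|^2.\tag{1}$$

Let $\hat f_S$ be the following multilinear polynomial in the indicator variables of the $m$ subsets of $S$. If the sets are independent and cover $S$, it equals $f_S$ of the resulting coloring. Otherwise it equals 0.

The sum $\hat f=\sum_S\hat f_S$ has degree at most $d$ in each of the $m$ groups of variables. Tensor powers of positive semidefinite matrices are positive semidefinite, so $\tilde{\mathbb E}^{\otimes m}[\hat f^2]\ge0$.

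The expectations $\tilde{\mathbb E}^{\otimes m}[\hat f_S\hat f_{S'}]$ and $\mu[f_Sf_{S'}]$ differ only through the event that $S\cup S'$ is not covered. That event has probability at most $2d(1-\rho)^m$. Thus $\mu[f^2]\ge-2d(1-\rho)^m\|f\|^2$. Applying this to $f-\mu[f]$ gives (1).

**Some system detects $f$.** Moving a summand of $f_S$ that depends only on $S'\subsetneq S$ into $f_{S'}$ changes neither $\mu[f]$ nor $\mu[f^2]$. Working downward in $|S|$, we may therefore assume that $\|f_S\|_\infty$ cannot be decreased by adding functions of proper subsets of $S$.

Let $w=2^{d+3}n$ and choose $R$ to maximize $w^{|R|}\|f_R\|_\infty$. Then
$$\|f\|\le2w^d\|f_R\|_\infty,\qquad \sum_{S\supsetneq R}\|f_S\|_\infty\le2^{-d-2}\|f_R\|_\infty.\tag{2}$$

Take a proper coloring $\alpha$ of $R$ and an injection $\beta:R\to[k]\setminus\alpha(R)$. For $J\subseteq R$, let $\alpha^J$ be the proper coloring equal to $\beta$ on $J$ and to $\alpha$ elsewhere. Set
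$$\Delta(\alpha,\beta)=\sum_{J\subseteq R}(-1)^{|J|}f_R(\alpha^J).$$

For uniform $\beta$, the restriction $\beta|_J$ is within total variation distance $d^2/(k-d)$ of a uniform injection that avoids only $\alpha(R\setminus J)$. Hence $\mathbb E_\beta\Delta(\alpha,\beta)$ equals $f_R(\alpha)$, plus functions of proper subsets of $R$, plus an error of at most
$$\frac{2^{d+1}d^2}{k-d}\|f_R\|_\infty\le\tfrac12\|f_R\|_\infty .$$
By the minimality of $f_R$, some pair $\alpha,\beta$ has $|\Delta(\alpha,\beta)|\ge\frac12\|f_R\|_\infty$.

Choose $B\supseteq\alpha(R)\cup\beta(R)$. In $\sum_J(-1)^{|J|}\mu^{B,R,\alpha^J}[f]$, every $f_S$ with $S\not\supseteq R$ cancels. By (2), this sum has absolute value at least $\frac14\|f_R\|_\infty$. So one of our systems has $|\mu[f]|\ge n^{-O(d)}\|f\|$.

Let $\bar\mu$ be the average of all the systems. It does not depend on $f$. By (1),
$$\bar\mu[f^2]\ge\big(n^{-O(d)}-8d(1-\rho)^m\big)\|f\|^2\ge0$$
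when $C$ is large. ∎

## 3. The pseudo-expectation for Theorem 2

Fix $1\le d\le T/4$ and put
$$\theta=d/T,\qquad Z=\theta^{-d},\qquad \eta=Z^{-4},\qquad \lambda=Z^{-C_1}n^{-1/2},\qquad \rho=Z^{-C_1}\lambda .$$
Here $C_1$ is a large absolute constant, and constants in $O(\cdot)$ do not depend on it. Since $Z\ge\max(4^d,T)$, any factor $2^{O(d)}T^{O(1)}$ is $Z^{O(1)}$.

We will obtain $\tilde{\mathbb E}[x_i]\ge\rho/2$. We may assume $\rho\ge1/n$, since otherwise a uniformly random singleton suffices.

Let $g_{ij}=-1$ if $ij\in E(G)$, and $g_{ij}=1$ otherwise. For any graph $H$ with vertices in $[n]$, not necessarily a subgraph of $G$, put $g(H)=\prod_{ij\in E(H)}g_{ij}$.

### Types

Each vertex of an auxiliary graph will be a *root* or a *ghost*. A root has type $*$. Each ghost has an independent uniform type $\xi=(t,s)\in[0,1]\times[0,\theta]$. We call $t$ its *time* and $s$ its *strength*. Define a symmetric kernel by
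$$K(*,*)=1,\qquad K((t,s),*)=s,\qquad K((t,s),(t',s'))=s\ \text{ if }t<t'.$$
Ties have probability zero, and we give them the value 0. Write $K(H)=\prod_{uv\in E(H)}K(\xi_u,\xi_v)$. Then $0\le K(H)\le\theta^{\mathrm{gh}(H)}$, where $\mathrm{gh}(H)$ counts the edges with a ghost endpoint.

For $|S|\le2d$ and $x_S=\prod_{i\in S}x_i$, define
$$\Lambda(x_S)=\sum_H\rho^{|S|}\lambda^{|V(H)\setminus S|}\,g(H)\,\mathbb E\,K(H).\tag{3}$$
The sum is over graphs with $S\subseteq V(H)\subseteq[n]$. The roots are the vertices of $S$. There are at most $T$ ghosts, and no ghost is isolated. Extend $\Lambda$ by linearity and by $x_i^2=x_i$.

Summing over the edges inside $S$ produces the factor $\prod_{\{i,j\}\subseteq S}(1+g_{ij})$. So $\Lambda(x_S)=0$ unless $S$ is independent, and $\Lambda$ satisfies the equations of $\mathrm{IS}(G)$.

We will use the following count. Fix at most $2T$ vertices, of which at most $2d$ are roots, and distinguish $e$ of them. Summing over the graphs in which every edge meets a distinguished vertex gives
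$$\sum_H\theta^{\mathrm{gh}(H)}\le\big(2^{2d}(1+\theta)^{2T}\big)^e=Z^{O(e)}.\tag{4}$$

### The property of $G$ that we use

A *shape over $O\subseteq[n]$* is a graph $H$ on $O\sqcup Y$, where $Y$ is an abstract set, together with two vertex sets $A,A'\supseteq O$. Its matrix is
$$M(a,a')=\sum_\varphi g(\varphi H).$$
Here $\varphi$ fixes $O$, maps $Y$ injectively into $[n]\setminus O$, and restricts to the assignments $a$ on $A$ and $a'$ on $A'$.

The *exponent* of a graph with boundaries $A,A'$ is $\mathrm{ex}=v+\mathrm{iso}-p$, where:

- $v$ is the number of vertices;
- $\mathrm{iso}$ is the number of isolated vertices outside $A\cup A'$;
- $p$ is the maximum number of vertex-disjoint $A$–$A'$ paths, with one-vertex paths allowed.

**Lemma 5.** With probability at least $1-2^{-T^3}$, all shapes with $|O|\le T$ and $|Y|\le2T$ satisfy $\|M\|\le T^{5|Y|}n^{\mathrm{ex}/2}$.

*Proof.* Edges inside $O$ contribute only a sign. Isolated vertices outside $A\cup A'$ contribute a scalar factor of at most $n^{\mathrm{iso}}$. Delete both, and let $y=|Y|$. The case $y=0$ is trivial.

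Choose $\pi:[n]\setminus O\to Y$ uniformly at random. Let $M_\pi$ keep only the maps with $\pi(\varphi(u))=u$ for all $u\in Y$. Then $M=y^y\,\mathbb E_\pi M_\pi$.

Fix $\pi$ and expand $\mathbb E_G\operatorname{tr}(M_\pi M_\pi^\top)^q$. Its terms are cyclic sequences $\varphi_1,\dots,\varphi_{2q}$ whose consecutive members agree alternately on $A'$ and on $A$. Distinct edges of $H$ cannot have the same image. So in a nonzero term, each image of each edge occurs at least twice.

It follows that every $u\in Y$ has at most $q$ images, because it lies in $A\cup A'$ or has an edge. A vertex of $A\cap A'$ has only one image.

Take $p$ disjoint $A$–$A'$ paths that include the one-vertex paths at $A\cap A'$. The $2q$ images of a path with $\ell$ edges form a connected graph with at most $q\ell$ edges, hence with at most $q\ell+1$ vertices. Altogether, at most $q(v-p)+y$ labels outside $O$ occur.

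There are at most $(2q)^{2qy}$ equality patterns among the labels. By convexity,
$$\mathbb E\|M\|^{2q}\le(2qy)^{2qy}n^{q(v-p)+y}.$$
Take $q=T^3$. Markov's inequality gives $\|M\|\le(8qy)^yn^{(v-p)/2}$, except with probability $4^{-2qy}n^y\le2^{-3T^3}$. We have $8qy\le T^5$, and there are $2^{O(T^2)}$ choices of $O$ and the shape. ∎

From now on, fix $G$ satisfying Lemma 5. This event does not depend on $d$. In Sections 3–5, all further expectations are over types.

**Lemma 6.** Fix $O$ with $|O|\le2d$, types on $O$, and $0\le i\le T$. Let $\mathcal H$ be a family of graphs, each consisting of $O$ and $i$ non-isolated ghosts in $[n]\setminus O$. Suppose that all of them induce the same graph on $O$, and that $\mathcal H$ is invariant under permutations of $[n]\setminus O$. Then
$$\Big|\sum_{H\in\mathcal H}\lambda^i g(H)\,\mathbb E\,K(H)\Big|\le\eta^i .$$

*Proof.* On each orbit, $\mathbb E\,K(H)$ is constant. Lemma 5 with $A=A'=O$ bounds the orbit's sum of $g(H)$ by $T^{5i}n^{i/2}$ in absolute value. By (4), the total is at most $(Z^{O(1)}\lambda\sqrt n)^i\le\eta^i$. ∎

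In particular, $|\Lambda(1)-1|\le2\eta$ and $|\Lambda(x_i)-\rho|\le2\eta\rho$. So $\tilde{\mathbb E}=\Lambda/\Lambda(1)$ proves Theorem 2, provided that $\Lambda(f^2)\ge0$ for all $f=\sum_{|U|\le d}f_Ux_U$.

Fix such an $f$. We may assume that $f_U=0$ unless $U$ is independent, and that $f\ne0$.

## 4. Factorization

### Ribbons

A *ribbon* $(H,U,U')$ is a graph with vertices in $[n]$ and two vertex sets $U,U'$ of size at most $d$, with no isolated vertex outside $U\cup U'$. We say that $A$ is *linked to* $B$ if there are $|A|$ disjoint paths from $A$ to $B$.

Given a graph $H$ and a source set $U$, put $\partial X=(U\cup N(X))\setminus X$. The function $|\partial X|=|U\cup X\cup N(X)|-|X|$ is submodular. By Menger's theorem, the maximum number of disjoint $U$–$B$ paths is $\min\{|\partial Y|:Y\cap B=\emptyset\}$.

Call $X$ *tight* if $|\partial Y|>|\partial X|$ for all $Y\subsetneq X$. A ribbon $\sigma=(H,U,A)$ is a *left ribbon from $U$ to $A$* if the set $X(\sigma)=V(H)\setminus A$ is tight, has $\partial X(\sigma)=A$, and meets every edge. In a left ribbon:

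- $A$ is linked to $U$;
- every vertex outside $U$ has an edge;
- $|A|<|U|$, unless $X(\sigma)=\emptyset$, in which case $A=U$ and there are no edges.

A *middle ribbon* $(H,A,A')$ has $|A|=|A'|$, with $A$ linked to $A'$.

A tight set $X$ splits a graph $H$ into two parts that share exactly $\partial X$. One is the left ribbon on $X\cup\partial X$ whose edges are those meeting $X$. The other is $H-X$. Conversely, gluing any graph to a left ribbon $\sigma$ along $A$ keeps $X(\sigma)$ tight.

**Lemma 7.** Let $U,B\subseteq V(H)$ with $|U|\le d$.

(a) There is exactly one tight set $X$ disjoint from $B$ such that $\partial X$ is linked to $B$ in $H-X$.

(b) If $X$ is tight and disjoint from $B$, then $(H,U,B)$ is a left ribbon if and only if $(H-X,\partial X,B)$ is.

*Proof.* Let $X$ be tight. Submodularity gives
$$|\partial(X\cup Y)|\le|\partial Y|,\quad\text{strictly unless }X\subseteq Y.\tag{5}$$
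Let $\partial'$ denote the boundary in $H-X$ with source $\partial X$. Then
$$\partial Y=\partial'(Y\setminus X)\quad\text{for }Y\supseteq X.\tag{6}$$

(a) By (6) and Menger's theorem, the linking condition says that $X$ minimizes $|\partial Y|$ among its supersets avoiding $B$. By (5), such an $X$ is a minimizer among all sets avoiding $B$, and it lies in every minimizer. This gives uniqueness. An inclusion-minimal minimizer is tight, which gives existence.

(b) Put $Y=V(H)\setminus B$. By (6), it suffices to show that $Y$ is tight if and only if $Y\setminus X$ is tight for $\partial'$. The forward direction follows from (6). For the converse, let $Y_0\subsetneq Y$. Then $|\partial Y_0|\ge|\partial(Y_0\cup X)|\ge|\partial Y|$. The first inequality is strict if $X\not\subseteq Y_0$, and the second is strict otherwise. ∎

### Chains

A *chain of depth $r\ge0$* is a sequence $\mathfrak c=(\gamma_r,\dots,\gamma_1,\tau,\gamma'_1,\dots,\gamma'_r)$. Here $\tau$ is a middle ribbon with boundaries $A_0,A'_0$. Each $\gamma_j$ is a left ribbon from $A_j$ to $A_{j-1}$, and each $\gamma'_j$ is a left ribbon from $A'_j$ to $A'_{j-1}$.

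Let $W_j$ be the union of the vertex sets of $\gamma_j,\dots,\tau,\dots,\gamma'_j$, and put
$$I_j=X(\gamma_j)\cap\big(W_{j-1}\cup X(\gamma'_j)\big),\qquad I'_j=X(\gamma'_j)\cap\big(W_{j-1}\cup X(\gamma_j)\big).$$
For each $j\ge1$ we require that:

- $I_j\cup I'_j\ne\emptyset$;
- $A_j$ is linked to $A_{j-1}\cup I_j$ in $\gamma_j$;
- $A'_j$ is linked to $A'_{j-1}\cup I'_j$ in $\gamma'_j$.

The quantity $|A_j|+|A'_j|$ strictly increases with $j$, so $r\le2d$.

A *triple* $(\sigma,\mathfrak c,\sigma')$ adds left ribbons $\sigma$ from some $U$ to $A_r$ and $\sigma'$ from some $U'$ to $A'_r$. It is *clean* if $X(\sigma)$, $W_r$ and $X(\sigma')$ are pairwise disjoint.

To *unfold* a chain or triple, take disjoint copies of its ribbons and glue consecutive copies along their common boundary $A_j$ or $A'_j$. The result is a simple graph whose vertices carry labels in $[n]$, possibly repeated. In an unfolded triple, the roots are the copy of $U$ in $\sigma$ and the copy of $U'$ in $\sigma'$. All other vertices are ghosts, with independent types.

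The *value* of a triple with unfolded graph $H$ is
$$f_Uf_{U'}\,\rho^{\#\text{roots}}\lambda^{\#\text{ghosts}}\,g(H)\,\mathbb E\,K(H),$$
where $g$ is evaluated on the labels.

**Lemma 8.** Ribbons correspond bijectively to clean triples of depth 0, with the ribbon as the unfolded graph. Non-clean triples of depth $r$ correspond bijectively to clean triples of depth $r+1$, with the same unfolded graph, labels and sets $U,U'$.

*Proof.* Given a ribbon $(H,U,U')$, apply Lemma 7(a) with source $U$ and target $U'$. This splits off a left ribbon $\sigma$ from $U$ to $A$. In the remainder, apply it with source $U'$ and target $A$. This splits off $\sigma'$ from $U'$ to $A'$, and leaves a ribbon $\tau$ in which $A'$ is linked to $A$.

Every $A$–$U'$ path in $\tau\cup\sigma'$ meets $A'$, and $A'$ is linked to $U'$ in $\sigma'$. Hence $A$ is linked to $U'$ in $\tau\cup\sigma'$ exactly when $A$ is linked to $A'$ in $\tau$. So the two linking conditions together say precisely that $\tau$ is a middle ribbon. Uniqueness in Lemma 7(a) gives the first bijection.

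For a non-clean triple, put $I=X(\sigma)\cap(W_r\cup X(\sigma'))$, and define $I'$ symmetrically. Apply Lemma 7(a) to $\sigma$ with target $A_r\cup I$. This splits $\sigma$ into a left ribbon $\sigma_1$ and a remainder $\gamma_{r+1}$, which is a left ribbon by (b). Do the same to $\sigma'$. The result is a clean triple of depth $r+1$ with $I_{r+1}=I$ and $I'_{r+1}=I'$.

Conversely, in a clean triple of depth $r+1$, glue the two outermost ribbons on each side. The results are left ribbons by (b). Cleanness gives $I=I_{r+1}$ and $I'=I'_{r+1}$. By uniqueness in (a), the two operations are inverse. ∎

By (3), $\Lambda(f^2)$ is the total value of the clean depth-0 triples with at most $T$ ghosts. Lemma 8 therefore gives, by telescoping,
$$\Lambda(f^2)=\sum_r(-1)^r\big(\text{total value of all depth-}r\text{ triples with at most }T\text{ ghosts}\big).\tag{7}$$

We now factor this sum. For $P\subseteq A$, $|A|\le d$, and types $\xi$ on $A$, define
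$$F_i(A,P;\xi)=\sum_\sigma f_U\,\rho^{|U\setminus A|}\lambda^i\,g(\sigma)\,\mathbb E[K(\sigma)\mid\xi].$$
The sum is over left ribbons from any $U$ to $A$ with $U\cap A=P$ and $|X(\sigma)\setminus U|=i$. The vertices of $U\setminus A$ are roots, and those of $X(\sigma)\setminus U$ are ghosts.

A *marked chain* is a chain, with outer boundaries $A=A_r$ and $A'=A'_r$, together with sets $P\subseteq A$ and $P'\subseteq A'$. In its unfolding, the roots are the copies of $P$ and $P'$ in the respective outer boundaries. Summing over marked chains with exactly $j$ ghosts, put
$$Q_j(F,F')=\sum(-1)^r\rho^{\#\text{roots}}\lambda^j\,g(\mathfrak c)\,\mathbb E\big[K(\mathfrak c)\,F(A,P;\xi)\,F'(A',P';\xi)\big].$$
Here $g(\mathfrak c)$ and $K(\mathfrak c)$ refer to the unfolded chain, and each of $F,F'$ reads the types on its own boundary. Then (7) becomes
$$\Lambda(f^2)=\sum_{i+j+l\le T}Q_j(F_i,F_l).\tag{8}$$

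### The intersection tradeoff

The *odd graph* of a chain has vertex set $W_r$ and boundaries $A_r,A'_r$. Its edges are the pairs that occur in an odd number of the chain's ribbons.

**Lemma 9.** If the unfolded chain has $m$ vertices, its odd graph satisfies $\mathrm{ex}\le m-\frac12(|A_r|+|A'_r|)$.

*Proof.* At depth 0 there is equality. For the inductive step, let subscripts 0 and 1 on $v,\mathrm{iso},p,\mathrm{ex}$ refer to the odd graphs before and after adding $\gamma_r,\gamma'_r$. Write
$$X=X(\gamma_r),\quad X'=X(\gamma'_r),\quad B=A_{r-1}\cup I_r,\quad B'=A'_{r-1}\cup I'_r,\quad D=(X\cap X')\setminus W_{r-1}.$$
Then
$$v_1=v_0+|X|+|X'|-|I_r|-|I'_r|+|D|.\tag{9}$$

Take $|A_r|$ disjoint paths in $\gamma_r$ from $A_r$ to $B$, each stopped when it first meets $B$. Except for their last vertices, they lie in $X\setminus I_r$, which meets no other ribbon. So they are paths of the new odd graph. Do the same in $\gamma'_r$. Call the elements of the disjoint union $B\sqcup B'$ *slots*. The ends of these paths *use* $|A_r|+|A'_r|$ slots.

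Next take $p_0$ disjoint $A_{r-1}$–$A'_{r-1}$ paths in the old odd graph. Trim each so that it meets $B$ only at its first vertex and $B'$ only at its last. Their edges remain odd, because an added edge inside $W_{r-1}$ has both ends in $B$ or both ends in $B'$. Add the one-vertex paths at $D$. This gives $p_0+|D|$ disjoint *bridges*, each with one slot in $B$ and one in $B'$.

Bridges with both slots used extend to disjoint $A_r$–$A'_r$ paths. So at least $p_0+|D|-p_1$ bridges have an unused slot.

A vertex counted by $\mathrm{iso}_1$ but not by $\mathrm{iso}_0$ must lie in $B\cup B'$. Indeed, the other old vertices keep their edges, and the other new vertices outside $A_r\cup A'_r$ have an edge that occurs only once. No slot of such a vertex is used. If it lies on a bridge, that bridge is a single vertex and has two unused slots. Counting unused slots therefore gives
$$(p_0+|D|-p_1)+(\mathrm{iso}_1-\mathrm{iso}_0)\le|B|+|B'|-|A_r|-|A'_r|.$$
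Combining this with (9),
$$\mathrm{ex}_1-\mathrm{ex}_0\le|X|+|X'|-(|A_r|-|A_{r-1}|)-(|A'_r|-|A'_{r-1}|).$$
Both differences in parentheses are nonnegative, and $m$ increases by $|X|+|X'|$. This completes the induction. ∎

## 5. Positivity

Let $\mathcal F$ be the span of $F_0,\dots,F_T$. Put
$$\kappa_A(\xi)=\prod_{\{u,v\}\subseteq A}\big(1+K(\xi_u,\xi_v)g_{uv}\big)\ge0 .$$
Let $\mathbb E_P$ denote expectation with type $*$ on $P$ and independent ghost types on the rest of $A$. Define
$$N_F(A,P)=\rho^{|P|}\lambda^{|A\setminus P|}\,\mathbb E_P\big[\kappa_A\,F(A,P;\xi)^2\big],\qquad \|F\|^2=\sum_{A,P}N_F(A,P).$$

We will show that $\|F\|^2$ is the main term of $\sum_jQ_j(F,F)$. The difficulty is that a vertex shared by the two boundaries may be marked as a root from one side only. The next lemma handles this.

**Lemma 10 (replacing roots by ghosts).** Let $F\in\mathcal F$, let $P,O\subseteq A$, and let $J\subseteq O\setminus P$. Then
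$$\mathbb E_{P\cup J}\big[\kappa_O\,F(A,P;\xi)^2\big]\le Z^{O(|J|+|A\setminus O|)}\,\mathbb E_P\big[\kappa_A\,F(A,P;\xi)^2\big].$$

*Proof.* We may assume that $P$ is independent, since otherwise $F(A,P;\cdot)=0$. A polynomial $p$ of degree at most $D$ satisfies
$$p(1)^2\le(D+1)^2\int_0^1p^2,\qquad p(1)^2\le(D+1)^2(4/\theta)^{2D}\,\frac1\theta\int_0^\theta p^2.\tag{10}$$
Both follow by expanding in Legendre polynomials $L_j$ and applying Cauchy–Schwarz, using $L_j(1)=1$ and $|L_j(y)|\le(2y)^j$ for $y\ge1$.

Put $h=\kappa_{O\setminus J}$. Let $a\in J$ and $P\subseteq P_1\subseteq(P\cup J)\setminus\{a\}$. Writing $F$ for $F(A,P;\xi)$, we claim that
$$\mathbb E_{P_1\cup\{a\}}[hF^2]\le Z^{O(1)}\,\mathbb E_{P_1}[hF^2].\tag{11}$$

Fix the strengths on $A\setminus P_1$. Set $t_a=1$, and fix distinct times in $(0,1)$ for the other vertices of $A\setminus P_1$. Let $p(x)$ be the value of $F$ after all these times are multiplied by $x\in(0,1]$. The scaling preserves their order, so it does not change $h$.

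The function $p$ is a polynomial of degree at most $T$. To see this, consider one ribbon $\sigma$ with $i\le T$ ghosts in $X(\sigma)$. Given the relative order of all the times, $K(\sigma)$ depends only on the strengths. The scaled times cut $[0,1]$ into intervals whose lengths are affine in $x$. The probability of each relative order is a constant times a monomial of degree $i$ in those lengths.

Restrict $\mathbb E_{P_1}$ to the event that $a$ has the latest time, and call that time $x$. Rescaling the other times has Jacobian $x^{|A\setminus P_1|-1}\ge x^{2d}$. The first inequality in (10), applied to $x^dp(x)$, gives
$$\mathbb E_{P_1}[hF^2]\ge(T+d+1)^{-2}\,\mathbb E[h\,p(1)^2].$$
On the right, $t_a=1$ and all other ghost coordinates are uniform.

When $t_a=1$, an edge from $a$ to a ghost $z\in X(\sigma)$ has weight $s_z$, exactly as if $a$ were a root. There are no edges inside $A$. The remaining edges at $a$ go to $U\setminus A$. There are at most $d$ of them, and each has weight $s_a$.

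So $p(1)$ is a polynomial of degree at most $d$ in $s_a$, and its value at $s_a=1$ is the value of $F$ at $\xi_a=*$. Since $h$ does not involve $a$, the second inequality in (10) proves (11).

Finally, $\kappa_O\le2^{d|J|}h$. Apply (11) once for each element of $J$. Under $\mathbb E_P$, every factor of $\kappa_A$ is at least $1-\theta\ge1/2$, because $P$ is independent. Hence $h\le2^{d(|J|+|A\setminus O|)}\kappa_A$ there, and the lemma follows. ∎

**Lemma 11.** For $F,F'\in\mathcal F$,
$$\sum_{j\le T}Q_j(F,F)\ge\tfrac12\|F\|^2,\qquad\text{and}\qquad |Q_j(F,F')|\le3\eta^{\max(j-d,0)}\|F\|\,\|F'\|\quad(j\le T).$$

*Proof.* The *core* of a chain is $O=\bigcap_{j=0}^r(A_j\cap A'_j)$. It labels exactly the unfolded vertices that lie in both outer boundaries. Let $e$ be the number of other unfolded vertices. Their labels lie outside $O$. A marked chain with $j\le T$ ghosts has at most $2T$ unfolded vertices, and $e\ge j-d$.

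Edges inside $O$ can occur only in $\tau$. Adding or deleting them affects no condition in the definition of a chain. Summing over them produces the factor $\kappa_O$. We therefore consider only chains with no edge inside $O$, and insert $\kappa_O$ into the expectation.

Fix $O$, $e$, $R=P\cap O$ and $R'=P'\cap O$. Put $b=|R\triangle R'|$ and
$$S_F(e,O,R)=\sum_{A\supseteq O,\ |A\setminus O|\le e}\ \ \sum_{P\subseteq A,\ P\cap O=R}N_F(A,P).$$
Group the marked chains with these data into orbits under permutations of $[n]\setminus O$.

*One orbit.* Fix a representative, and let $\nu=|O|+e-\frac12(|A|+|A'|)$. Each non-core vertex lies in at most one unfolded outer boundary, so $\nu\ge e/2$.

Summing over all injective relabelings counts each member of the orbit equally often. For fixed types on the unfolded graph, this sum of $g(\mathfrak c)FF'$ equals $u^\top Mu'$. Here $M$ is the matrix of the odd graph, and $u,u'$ list the values of $F,F'$ over the assignments to the respective boundaries. Lemmas 5 and 9 give
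$$\|M\|\le Z^{O(e)}n^{\nu/2}.$$
By Cauchy–Schwarz, the orbit's contribution has absolute value at most
$$\rho^{\#\text{roots}}\lambda^{\#\text{ghosts}}\,\theta^{\mathrm{gh}(\mathfrak c)}\,\|M\|\,\Big(\mathbb E[\kappa_O\|u\|_2^2]\;\mathbb E[\kappa_O\|u'\|_2^2]\Big)^{1/2}.$$

The roots in the left boundary are $P\cup(R'\setminus R)$. Each pair of sets $(A,P)$ arises from at most $e!\le Z^{O(e)}$ boundary assignments. So Lemma 10 with $J=R'\setminus R$ gives
$$\mathbb E[\kappa_O\|u\|_2^2]\le Z^{O(e+b)}\,\frac{S_F(e,O,R)}{\rho^{|P|}\lambda^{|A\setminus P|}},$$
and similarly for $u'$. The number of roots is $|P|+|P'|-|R\cap R'|$, so
$$\frac{\rho^{\#\text{roots}}\lambda^{\#\text{ghosts}}}{\big(\rho^{|P|+|P'|}\lambda^{|A\setminus P|+|A'\setminus P'|}\big)^{1/2}}\le\lambda^\nu(\rho/\lambda)^{b/2}.$$
Since $\lambda\sqrt n=\rho/\lambda=Z^{-C_1}$, the orbit contributes at most
$$\theta^{\mathrm{gh}(\mathfrak c)}\,Z^{O(e+b)-C_1(e+b)/2}\,\big(S_F(e,O,R)\,S_{F'}(e,O,R')\big)^{1/2}.\tag{12}$$

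*Counting orbits.* If $e=0$, there is one orbit. It has depth 0 and $V(\tau)=A=A'=O$. If $e\ge1$, number the non-core vertices. An orbit is then determined by:

- the depth;
- for each non-core vertex, the interval of the list $A_r,V(\gamma_r),A_{r-1},\dots,V(\tau),\dots,A'_r$ to which it belongs;
- which non-core vertices are roots, and which have equal labels;
- the unfolded edge set, since each edge belongs to the innermost ribbon containing both its ends.

The first three items allow $Z^{O(e)}$ choices. By (4), the sum of $\theta^{\mathrm{gh}(\mathfrak c)}$ over the last item is $Z^{O(e)}$. So for large $C_1$, the sum of (12) over all orbits is at most
$$\Big(\frac{\eta}{d+1}\Big)^e\eta^{b}\,\big(S_F(e,O,R)\,S_{F'}(e,O,R')\big)^{1/2}.$$

*Summation.* The symmetric matrix $(\eta^{|R\triangle R'|})_{R,R'\subseteq O}$ has row sums at most $(1+\eta)^d\le2$. Also $\sum_{O,R}S_F(e,O,R)\le(d+1)^e\|F\|^2$. By Cauchy–Schwarz, the absolute contributions of all orbits with a given $e$ sum to at most $2\eta^e\|F\|\|F'\|$. Summing over $e\ge\max(j-d,0)$ proves the second assertion.

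Now take $F'=F$. The terms with $e=b=0$ sum to exactly $\|F\|^2$. The terms with $e=0<b$ contribute at most $((1+\eta)^d-1)\|F\|^2$ in absolute value. The terms with $e\ge1$ contribute at most $3\eta\|F\|^2$. Since $\eta\le2^{-8d}$, the first assertion follows. ∎

### Completing the proof of Theorem 2

Write $\|f\|_1=\sum_U|f_U|$ and $F=\sum_{i\le T}F_i$.

A left ribbon from $U$ to $A$ can induce at most $4^{d|U\setminus A|}$ different graphs on $U\cup A$. By Lemma 6, the coefficient of $f_U$ in $F_i(A,P;\xi)$ therefore has absolute value at most
$$(4^d\rho)^{|U\setminus A|}\eta^i.\tag{13}$$
We have $4^d\rho\le1/2$ and $\rho^{|P|}\lambda^{|A\setminus P|}\kappa_A\le(2^d\lambda)^{|A|}\le1$. There are at most $(3n)^d$ pairs $(A,P)$. Hence
$$\|F_i\|\le(3n)^{d/2}\eta^i\|f\|_1.\tag{14}$$

For a lower bound on $\|F\|$, choose $A$ to maximize $(3n)^{|A|}|f_A|$. Then $A$ is independent, and
$$\sum_{U\supsetneq A}|f_U|\le\tfrac12|f_A|,\qquad\|f\|_1\le\tfrac32(3n)^d|f_A|.$$
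In $F(A,A;*)$, the coefficient of $f_A$ is 1. The only other coefficients belong to sets $U\supsetneq A$, and by (13) they have absolute value at most 1. So $|F(A,A;*)|\ge|f_A|/2$. Using $\rho\ge1/n$,
$$\|F\|^2\ge N_F(A,A)\ge\tfrac19\,n^{-d}(3n)^{-2d}\|f\|_1^2.\tag{15}$$

By (8),
$$\Lambda(f^2)=\sum_{j\le T}Q_j(F,F)-\sum_{\substack{i,j,l\le T\\ i+j+l>T}}Q_j(F_i,F_l).$$
By Lemma 11 and (14), each term of the last sum is at most $3(3n)^d\eta^{T-d}\|f\|_1^2$ in absolute value. Also $\eta^{T-d}\le2^{-6dT}\le n^{-6d}$. Together with Lemma 11 and (15), this gives
$$\Lambda(f^2)\ge\Big(\tfrac1{18}\,9^{-d}n^{-3d}-3^{d+1}(T+1)^3n^{-5d}\Big)\|f\|_1^2>0$$
for large $n$, uniformly in $d$. This proves Theorem 2, and hence Theorem 1. ∎

## 6. Proof of Corollary 4

**Lower bound.** Take $d=\lfloor c\,\varepsilon T/\log(1/\varepsilon)\rfloor$ with $c$ small. The lower limit on $\varepsilon$ ensures $d\ge1$. Since $x\log(1/x)$ is increasing near 0,
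$$d\log(T/d)\le c\,(2+\log(1/c))\,\varepsilon T.$$
So $(T/d)^{Cd}\le n^\varepsilon$, and Theorem 1 applies.

**Upper bound.** This is the conditioning argument of Feige and Krauthgamer [FK]. Let $r\le\frac34\log n$, and suppose $\mathrm{Col}_k(G)$ has a pseudo-expectation of degree $2r+2$. Some color class gives a pseudo-expectation for $\mathrm{IS}(G)$ of value $\omega=\tilde{\mathbb E}[X]\ge n/k$, where $X=\sum_ix_i$. We show that $\omega=O(\sqrt{n/2^r})$. We may assume $\omega>r$.

We have $\sum_i\tilde{\mathbb E}[x_iX]=\tilde{\mathbb E}[X^2]\ge\omega\sum_i\tilde{\mathbb E}[x_i]$. Terms with $\tilde{\mathbb E}[x_i]=0$ vanish by Cauchy–Schwarz. So some $i$ has $\tilde{\mathbb E}[x_iX]\ge\omega\,\tilde{\mathbb E}[x_i]>0$.

The functional $h\mapsto\tilde{\mathbb E}[x_ih]/\tilde{\mathbb E}[x_i]$ is a pseudo-expectation on the non-neighbors of $i$. Its degree is lower by 2, and its value is at least $\omega-1$. After $r$ such steps we have a degree-2 pseudo-expectation of value $\omega'\ge\omega-r$ on the common non-neighborhood $N$ of some $r$ vertices.

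Let $g_N$ be the matrix $(g_{ij})_{i,j\in N}$ with zero diagonal. For this last pseudo-expectation,
$$\omega'^2\le\tilde{\mathbb E}\Big[\Big(\sum_{i\in N}x_i\Big)^2\Big]=\tilde{\mathbb E}[x^\top(I+g_N)x]\le(1+\|g_N\|)\,\omega'.$$

For a fixed set of $r$ vertices, the edges inside $N$ are independent of $N$. The Chernoff bound and the standard norm bound for random sign matrices give $\|g_N\|=O(\sqrt{n/2^r})$, except with probability $\exp(-\Omega(n^{1/4}))$. A union bound covers all sets of $r$ vertices.

Thus $n/k=O(\sqrt{n/2^r})$, that is, $k=\Omega(2^{r/2}\sqrt n)$. For $k=\lceil n^{1/2+\varepsilon}\rceil$ and $\varepsilon\le1/4$, this fails at some $r=2\varepsilon\log n+O(1)$. ∎
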